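\documentclass[12pt,fleqn]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\er}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\II}{\mathcal I}
\newcomm\UU{}
\providecommand{\UU}{}
\renewcommand{\UU}{\mathcal U}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\hT}{\widehat T}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Primariness of $\ell_\infty/c_0$]{On the failure of primariness of $\ell_\infty/c_0$}
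\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is relatively consistent with ZFC that the Banach space $\ell_\infty/c_0$ is not primary. Drewnowski and Roberts showed that it is primary under the continuum hypothesis, so the question, raised by Leonard and Whitfield, is undecidable. In our model $\ell_\infty/c_0$ is isomorphic to $Y_0\oplus Y_1$, where for each $i$ the spaces $\ell_\infty/c_0, Y_i, Y_i^2,\ldots$ are pairwise nonisomorphic.

The proof examines the functionals $T^*\delta_p$ at the points where their norm is nearly maximal. This leads to an index that separates the summands from the whole space.
\end{abstract}

\maketitle

\section{Introduction}

We write $Z$ for the real Banach space $\ell_\infty/c_0$ and identify it with $C(\omega^*)$, where $\omega^*=\beta\omega\sm\omega$. A Banach space is {\em primary} if, whenever it is isomorphic to $Y_0\oplus Y_1$, it is isomorphic to $Y_0$ or to $Y_1$. By classical theorems of Pe\l czy\'nski and Lindenstrauss, both $c_0$ and $\ell_\infty$ are primary, see \cite{LT}. The following question goes back to Leonard and Whitfield \cite{LW}.

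\begin{problem}\label{in:1}
Is $\ell_\infty/c_0$ primary?
\end{problem}

Drewnowski and Roberts \cite{DR} proved that in every decomposition of $Z$ one summand contains a complemented copy of $Z$. Under the continuum hypothesis (CH) the space $Z$ is isomorphic to $\ell_\infty(Z)$, and they concluded that the answer to \ref{in:1} is then positive. Later work showed that this argument cannot be carried out in ZFC. Brech and Koszmider \cite{BK} proved that in the Cohen model $Z$ is not isomorphic to $\ell_\infty(Z)$. Dow \cite{Do} proved that under the proper forcing axiom (PFA) the extension operator used in \cite{DR} does not exist. These results do not decide \ref{in:1} and, as far as we know, no model with a negative answer has been found.

We give such a model. Starting from PFA, we force with partial functions $\omega\to 2$ that have coinfinite domains, ordered by almost inclusion. This adds a $P$-point which cuts $\omega^*$ into two halves, and so splits $Z$ into two summands. We show that neither of them is isomorphic to $Z$ (Theorem \ref{ip:4}). The extension satisfies Martin's axiom. Only one consequence of PFA is needed for Theorem \ref{ip:4}, and it can be forced without large cardinals, so Problem \ref{in:1} is undecidable in ZFC (Theorem \ref{rq:1}).

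Our way of analysing operators comes from Plebanek \cite{Pl}. For an operator $T$ into a space of continuous functions he considers the functionals $\nu_p=T^*\delta_p$ and the {\em envelope} $p\mapsto\|\nu_p\|$. When the envelope is continuous, no mass of $\nu_p$ is lost by cancellation in a limit, and an embedding can be treated as if it were positive (\cite{Pl}, Lemma 2.2 and Theorem 6.3). We use this idea on the open set where the envelope is nearly maximal, and hence nearly constant. There a single value $Th(p)$ tells us where almost all the mass of $\nu_p$ lies. This lets us approximate $T$ by a matrix on that set, lower the envelope by subtracting a multiple of the matrix, and repeat. The functionals $T^*\delta_p$ were applied to automorphisms of $Z$ by Koszmider and Rodr\'{\i}guez-Porras \cite{KRP}.

Several other ingredients are borrowed. Forcings of the above kind were introduced by Veli\v{c}kovi\'c \cite{Ve}. Dow and Shelah \cite{DS} used them to obtain a two-to-one image of $\omega^*$ that is not homeomorphic to $\omega^*$; this is the closest topological predecessor of our result. Freezing a gap is Kunen's technique, see \cite{Ba}, and Shelah and Stepr\=ans \cite{SS} applied it to automorphisms of $\mathcal P(\omega)/{\rm fin}$. Continuous liftings were derived from Silver-like forcings by Farah and Shelah \cite{FS}, and the use of stability theorems to improve liftings follows Farah \cite{Fa}. Our index comes from a pair of representations that agree modulo an ideal, as in the work of Cuntz \cite{Cu}.

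Section 2 fixes the notation and lists the theorems we quote. Section 3 contains the facts on Silver forcing that we need. In section 4 we represent operators by matrices near the generic ultrafilter, and in section 5 we define the index and prove the main result. In section 6 we remove the large cardinal assumption and add some comments.

\section{Preliminaries}

We identify a subset of $\omega$ with its characteristic function, and a natural number with the set of its predecessors. The unit vectors are denoted by $e_k$. For $u\in\ell_\infty$ and $p\in\omega^*$ we write $u(p)=\lim_p u$, and for $B\sub\omega$ we put $B^*=\{p\in\omega^*: B\in p\}$.

A {\em block sequence} is a sequence $(F_s)_{s\in\omega}$ of pairwise disjoint finite subsets of $\omega$, some of which may be empty. We then write $F(A)=\bigcup_{s\in A}F_s$. A {\em matrix} is a bounded sequence $M=(\mu_n)_n$ in $\ell_1$, whose terms are called rows. It acts on $\ell_\infty$ by $Mx=(\mu_n(x))_n$, and we put $\mu_p(x)=Mx(p)$ for $p\in\omega^*$.

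The first result we quote is due to Kalton and Roberts \cite{KR}.

\begin{theorem}\label{pr:1}
Let $\phi$ be a real function on the subsets of a finite set $L$. Suppose that $\phi(\emptyset)=0$ and $|\phi(y\cup y')-\phi(y)-\phi(y')|\le\eps$ for disjoint $y,y'$. Then there is a signed measure $\mu$ on $L$ such that $|\phi(y)-\mu(y)|\le 45\eps$ for every $y\sub L$.
\end{theorem}

We call a function $\phi$ as in Theorem \ref{pr:1} {\em $\eps$-additive}.

\begin{theorem}\label{pr:2}
\begin{itemize}
\item[(i)] Let $\Delta$ be a bounded operator on an AM-space such that $\|\Delta v^l\|\to 0$ for every bounded disjoint sequence $(v^l)_l$. Then $\Delta$ is strictly singular.
\item[(ii)] Two Fredholm operators whose difference is strictly singular have the same index.
\end{itemize}
\end{theorem}

In (i) the operator is $M$-weakly compact, hence weakly compact, and AM-spaces have the Dunford--Pettis property; see Chapter 5 of \cite{AB}. Part (ii) is Kato's theorem, see 2.c.10 in \cite{LT}.

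PFA states that for every proper poset and every family of $\aleph_1$ dense sets there is a filter meeting them all. For proper forcing and its iterations we refer to \cite{Ba} and \cite{Sh}. The ground model is denoted by $V$.

\section{Silver extensions}

Consider a countably infinite set of {\em sites}, identified with $\omega$, and one of the following two functions on its subsets:
\[\vf(A)=|A|\qquad\mbox{or}\qquad \vf(A)=\sup_k|A\cap S_k|,\]
where $(S_k)_k$ is a partition into finite sets of unbounded size. Call $A$ {\em large} if $\vf(A)=\infty$. A site is {\em free} for a partial function $a$ if it lies outside $\dom a$. Let $\bS$ be the set of partial functions $\omega\to 2$ with a large set of free sites, ordered by extension. For the first choice of $\vf$ this is Silver forcing.

An $\bS$-generic filter consists of the conditions contained in a {\em generic function} $z:\omega\to 2$. The family $\II$ of their domains is a maximal ideal of $\mathcal P(\omega)\cap V$, and it contains all the sets from $V$ that are not large. A finite change of $z$ gives another generic function with the same $\II$.

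For a block sequence $(F_s)_s$ we also use an auxiliary forcing $\bS^+$. Its conditions are the triples $c=(a,x,h)$, where
\[a\in\bS,\qquad x\sub F(\dom a),\qquad h:F(\dom a)\to\{-1,0,1\}.\]
We regard $h$ as a vector vanishing off its domain. We put $(a',x',h')\le (a,x,h)$ if $a'\supseteq a$, $x'\cap F(\dom a)=x$, and $h'$ agrees with $h$ at {\em all but finitely many} points of $F(\dom a)$. We write $c'\le^* c$ if finitely many exceptions are allowed in all three coordinates. An $\bS^+$-generic filter $\Gamma$ determines an $\bS$-generic function $z$ and a set $\mathbf x$, the union of the second coordinates. The map $c\mapsto a$ is a projection of forcings. So if $z$ is $\bS$-generic and $a\sub z$, then in a further extension $z$ comes from a generic filter containing $(a,x,h)$.

\begin{lemma}\label{se:1}
\begin{itemize}
\item[(i)] $\bS^+$ is proper.
\item[(ii)] If $\dot w$ is a name for a sequence of rationals, then densely many conditions force that $\dot w(n)=\Phi_n(z,\mathbf x)$ for all $n$, where $(\Phi_n)_n\in V$ and each $\Phi_n$ depends on finitely many coordinates.
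\item[(iii)] In $V[\Gamma]$, every countable subset of $\Gamma$ has a $\le^*$-lower bound in $\Gamma$.
\end{itemize}
In particular $\bS$ is proper and, in $V[z]$, any countably many members of $\II$ are almost contained in a single member of $\II$.
\end{lemma}

\begin{proof}
Let $r$ be a finite set of free sites of $c$, and let $\DD$ be open and dense. There are finitely many ways to define the three coordinates over $r$. We treat them in turn: add the current one to the condition, pass to an extension in $\DD$, and erase what lies over $r$. A finite change of $h$ gives an equivalent condition, so all three coordinates can be kept increasing. The resulting condition leaves $r$ free, and each of its extensions to $r$ lies in $\DD$. We call this procedure a {\em sweep} over $r$.

Given open dense sets $\DD_j$, we sweep over sets $r_0\sub r_1\sub\ldots$, choosing $r_j$ among the sites that are still free, with $\vf(r_j)\ge j$. The union $c'$ of the conditions obtained is a condition. Its finitely many extensions to $r_j$ are predense below $c'$ and belong to $\DD_j$.

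For (i), let the $\DD_j$ be the open dense sets of a countable elementary submodel, and perform each sweep inside that model. For (ii), let $\DD_j$ consist of the conditions deciding $\dot w(j)$, and note that the values of $h$ over $r_j$ do not affect the decision. For (iii), given names $\dot c_j$ for members of $\Gamma$, let $\DD_j$ consist of the conditions that decide $\dot c_j$ and extend it. The last sentence is the case in which all $F_s$ are empty.
\end{proof}

\begin{lemma}\label{se:2}
Work in $V[z]$. Let $(\Lambda_s)_s\in V$ be a sequence of finite sets, each with a distinguished element $0$. Let $\KK$ be either $\II$ or the ideal of finite sets. Consider the poset of those $f\in V$ that belong to $\prod_{s\in D}\Lambda_s$ for some $D\in\KK$, and let $\DD_j$, $j\in\omega$, be dense in it. Then there is $f\in V\cap\prod_s\Lambda_s$ that extends a member of every $\DD_j$ and satisfies $\{s: f(s)\neq 0\}\in\II$.

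In particular, every comeager subset of $\prod_s\Lambda_s$ contains a point from $V$.
\end{lemma}

\begin{proof}
Below any condition forcing the assumptions, we build in $V$ increasing sequences of conditions $a$, finite sets $r$ of their free sites, and partial functions $f$. We keep $\dom f\sub r\cup\dom a$ and $f=0$ on $r$.

At stage $j$ we enlarge $r$ so that $\vf(r)\ge j$, and put $f=0$ on the new sites. Then we sweep over $r$. For each $\tau\in 2^r$ we extend $a$ off $r$, and extend $f$, so that $a\cup\tau$ forces $f\in\dot\DD_j$ and $\dom f\sub r\cup\dom a$.

Finally, let $f$ be the union of the partial functions, with the value $0$ at the remaining sites. The union of the conditions $a$ is a condition. Its domain contains $\{s:f(s)\ne 0\}$, and it forces that $f$ is as required.
\end{proof}

\begin{lemma}\label{se:3}
Work in $V[z]$. Let $(H_k)_k\in V$ be a block sequence, and let $\MM$ be a maximal ideal of $\mathcal P(\omega)\cap V$ containing the finite sets. Suppose that a matrix $M=(\mu_n)_n$ sends into $c_0$ every bounded $x\in V$ that is supported by $H(D)$ for some $D\in\MM$. Then $\|\mu_n\uhr H(\omega)\|\to 0$.
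\end{lemma}

\begin{proof}
Suppose that these norms exceed some $\eps>0$ infinitely often. We have $\|\mu_n\uhr H(m)\|\to 0$ for every $m$. Hence, for every $j$, the pairs $(D,x)\in 2^\omega\times\{-1,1\}^{H(\omega)}$ such that $\mu_n(x\uhr H(D))>\eps/2$ for some $n\ge j$ form a dense open set. The same holds with $\omega\sm D$ in place of $D$. By Lemma \ref{se:2} some pair from $V$ lies in all these sets. This is impossible, since $D$ or its complement belongs to $\MM$.
\end{proof}

\section{Envelopes and matrices}

In this section we assume that $V$ satisfies PFA, and we fix $\bS$ and a block sequence $(F_s)_s$ in $V$. The letters $A$ and $D$ stand for sets of sites that belong to $V$.

In $V[z]$, let $X$ be the set of bounded vectors from $V$ that are supported by $F(D)$ for some $D\in\II$. Let $X_A$ consist of the members of $X$ supported by $F(A)$. A {\em sign vector} is a member of $X$ with values in $\{-1,0,1\}$. Operators and functionals on $X$ are assumed to be bounded and linear over the reals of $V$, and $\|\cdot\|_A$ is their norm on $X_A$. For a functional $\lambda$, the number $\|\lambda\|_A$ is finitely additive in $A$ and can be computed on sign vectors.

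Consider in $V[z]$ an operator $T:X\to Z$ with $\|T\|\le 1$, where $Z$ is computed in $V[z]$. For every $x\in X$ choose a representative $\hT x$ of $Tx$ with rational values bounded by $\|x\|$. We fix names for $T$ and $\hT$ that are forced to have these properties. Put $\nu_p(x)=Tx(p)$ for $p\in\omega^*$, so that $p\mapsto\|\nu_p\|$ is the envelope of $T$.

Let $\delta=10^{-5}$. For a sign vector $h$ we define
\[B_{h,j}=\Big\{n\ge j:\ \hT h(n)>1-\delta,\ \sum_{k\in F(j)}|\hT e_k(n)|\le\delta\Big\},\qquad K_h=\bigcap_j B_{h,j}^*.\]
The envelope is nearly maximal on $K_h$. We use this through the next lemma.

\begin{lemma}\label{em:1}
Let $h$ be a sign vector supported by $F(D)$.
\begin{itemize}
\item[(i)] $\|\nu_p\|_{\omega\sm D}\le 1-\nu_p(h)$ for every $p$.
\item[(ii)] If $p\in K_h$ then $\nu_p(h)\ge 1-\delta$, and $\|\nu_p\|_r\le\delta$ for every finite $r$.
\item[(iii)] If $u\in\ell_\infty$ and $|u|<\eps$ on $K_h$, then $|u|<\eps$ on some $B_{h,j}$.
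\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $\|\nu_p\|_D+\|\nu_p\|_{\omega\sm D}\le 1$, and (ii) from the definition. If (iii) fails, choose $n_j\in B_{h,j}$ with $|u(n_j)|\ge\eps$. Any cluster point of $(n_j)_j$ lies in $K_h$, a contradiction.
\end{proof}

The following lemma is the only place in sections 4 and 5 where PFA is applied.

\begin{lemma}\label{em:2}
The forcing $\bS^+$ forces that there is a sequence $w$ of rationals from $[-1,1]$ such that
\[|Tx(p)-w(p)|\le 14\delta\quad\mbox{whenever } (a,x,h)\in\Gamma\mbox{ and } p\in K_h.\]
\end{lemma}

\begin{proof}
Put $B^+_h=\{n:\hT h(n)>1-5\delta\}$. Say that $(a,x,h)$ and $(a',x',h')$ {\em conflict} if
\[|\hT x(n)-\hT x'(n)|>12\delta\quad\mbox{for some } n\in B^+_h\cap B^+_{h'}.\]
This is a statement of the forcing language of $\bS$. An {\em obstruction} consists of conditions $d_\xi=(a_\xi,x_\xi,h_\xi)\in\bS^+$ and $b_{\xi\eta}\in\bS$, for $\xi<\eta<\omega_1$, and of finite sets $r_j$ with $\vf(r_j)\ge j$, such that
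\begin{itemize}
\item[(a)] any two of the functions $b_{\xi\eta}$ agree on their common domain, and their domains are disjoint from every $r_j$;
\item[(b)] $x_\xi$ and $x_\eta$ agree on $F(\dom a_\xi\cap\dom a_\eta)$;
\item[(c)] $b_{\xi\eta}$ extends $a_\xi$ and $a_\eta$, and forces that $d_\xi$ and $d_\eta$ conflict.
\end{itemize}

There is no obstruction in $V$. Indeed, given one, $b=\bigcup b_{\xi\eta}$ is a condition by (a). Force with $\bS$ below $b$, and put $x=\bigcup_\xi x_\xi\in X$. By (b) and Lemma \ref{em:1}(i), for each $\xi$ there is $m$ such that $|\hT x(n)-\hT x_\xi(n)|\le 6\delta$ for $n\in B^+_{h_\xi}\sm m$. Since $\omega_1$ is preserved, two indices have the same $m$ and the same first $m$ values of $\hT x_\xi$. The corresponding conditions do not conflict, contrary to (c).
\medskip

Suppose now that some $c^0\in\bS^+$ forces that there is no $w$ as in the statement. We shall find a proper forcing that adds an obstruction made of conditions from $V$, with (c) computed in $V$. Each instance of (a)--(c) involves finitely many of these $\aleph_1$ objects. A filter deciding all of them, given by PFA, therefore yields an obstruction in $V$, and this will finish the proof.

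Add a generic $\Gamma\ni c^0$, and then collapse its cardinality to $\aleph_1$ with countable conditions. By Lemma \ref{se:1}(iii) there are $c_\alpha=(a_\alpha,x_\alpha,h_\alpha)\in\Gamma$, $\alpha<\omega_1$, such that $c_\alpha\le c^0$ and every $c\in\Gamma$ satisfies $c_\alpha\le^* c$ for all large $\alpha$.
\medskip

\noindent{\sc Claim.} Any uncountable sets $I,J\sub\omega_1$ have uncountable subsets $I',J'$ such that $c_\alpha$ and $c_\beta$ conflict for all $\alpha\in I'$ and $\beta\in J'$.
\medskip

Call a pair $(n,t)$ {\em frequent} for $I$ if $n\in B^+_{h_\alpha}$ and $\hT x_\alpha(n)=t$ for uncountably many $\alpha\in I$. For all but countably many $\alpha\in I$, every pair $(n,\hT x_\alpha(n))$ with $n\in B^+_{h_\alpha}$ is frequent for $I$; call such $\alpha$ typical. The same applies to $J$. If the Claim fails, then $|t-t'|\le 12\delta$ whenever $(n,t)$ is frequent for $I$ and $(n,t')$ is frequent for $J$. Choose $w(n)$ so that $(n,w(n))$ is frequent for $J$ if this is possible, and put $w(n)=0$ otherwise. The collapse adds no reals, so $w\in V[\Gamma]$.

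Let $c=(a,x,h)\in\Gamma$ and $p\in K_h$. Take typical $\alpha\in I$ and $\beta\in J$ with $c_\alpha,c_\beta\le^* c$. The vector $h_\alpha-h$ is the sum of a finitely supported vector of norm at most $2$ and a vector of norm at most $1$ vanishing on $F(\dom a)$. By Lemma \ref{em:1} we get $\nu_p(h_\alpha)\ge 1-4\delta$. In the same way $\nu_p(h_\beta)\ge 1-4\delta$ and $|\nu_p(x_\alpha-x)|\le 2\delta$. Thus $B^+_{h_\alpha}\cap B^+_{h_\beta}\in p$, and on this set $|\hT x_\alpha-w|\le 12\delta$. Hence $|Tx(p)-w(p)|\le 14\delta$. This contradicts the choice of $c^0$ and proves the Claim.
\medskip

Let $r$ be a finite set of free sites of $c^0$. Changing $z$ on $r$ transforms $\Gamma$ into another generic filter containing $c^0$, whose members are finite modifications of those of $\Gamma$. So the Claim holds also when conflicts are evaluated with the changed function, provided that the domains of the $a_\alpha$, $\alpha\in I\cup J$, are disjoint from $r$.

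Let $\bF$ consist of the triples $(r,D,H)$, where $r\sub\omega$ and $H\sub\omega_1$ are finite, $D\in\II$ is disjoint from $r$ and contains $\dom a_\alpha$ for $\alpha\in H$, and $z\uhr D$ forces over $V$ that the conditions $c_\alpha$, $\alpha\in H$, pairwise conflict. A triple is stronger if all its coordinates are larger.

We check that $\bF$ is ccc. Given uncountably many triples, we may assume that they have the same $r$ and that the sets $H$ form a $\Delta$-system with petals of the same size. Apply the Claim repeatedly, once for each pair of positions in the petals and each change of $z$ on $r$. We find two triples such that every member of the first petal conflicts with every member of the second, whatever values $z$ is given on $r$. Hence there is $D\in\II$, disjoint from $r$ and containing the middle coordinates of both triples, such that $(z\uhr D)\cup\tau$ forces these conflicts for every $\tau\in 2^r$. Then $z\uhr D$ forces them as well, so the two triples are compatible.

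By ccc, some condition forces that uncountably many of the triples $(\emptyset,\dom a_\alpha,\{\alpha\})$ are in the generic filter. We force below it, and let $(d_\xi)_\xi$ enumerate the corresponding $c_\alpha$. The triples with $\vf(r)\ge j$ are dense, because $\omega\sm D$ is large for $D\in\II$. So the generic filter provides sets $r_j$ and conditions $b_{\xi\eta}$ of the form $z\uhr D$ that satisfy (a)--(c). All three steps of our forcing are proper, and the proof is complete.
\end{proof}

\begin{lemma}\label{em:3}
In $V[z]$ there are $A\notin\II$ and countably many matrices $M^t=(\mu^t_n)_n$, with rows of norm at most $6$, having the following property. For every sign vector $h\in X_A$ there is $t$ such that $\|\nu_p-\mu^t_p\|_A\le 1/5$ for all $p\in K_h$.
\end{lemma}

\begin{proof}
By Lemmas \ref{em:2} and \ref{se:1}(ii) and by genericity, there is a condition $(a^1,x^1,h^1)$ with $a^1\sub z$ which forces that $w(n)=\Phi_n(z,\mathbf x)$ is as in Lemma \ref{em:2}. Let $A=\omega\sm\dom a^1$. For $y\sub F(A)$ we write $\Phi_n(y)$ for $\Phi_n(z,x^1\cup y)\in[-1,1]$. We claim that the following holds in $V[z]$.
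\begin{itemize}
\item[$(*)$] Let $D\in\II$, $D\sub A$, and let a sign vector $h$ and a set $x\in V$ be supported by $F(D)$. Then there are $j$ and $y\sub F(A)$ such that $y\cap F(D)=x$ and $|\Phi_n(y)-\hT x(n)|<15\delta$ for all $n\in B_{h,j}$.
\end{itemize}
Indeed, in a further extension $z$ comes from a generic filter containing $(a^1\cup z\uhr D,\,x^1\cup x,\,h^1+h)$, and hence containing $(z\uhr D,x,h)$. By Lemma \ref{em:1}(iii), $y=\mathbf x\cap F(A)$ works for some $j$. For this $j$ the requirements on $y$ form a sequence of clopen conditions coded in $V[z]$. By compactness they can be met in $V[z]$.
\medskip

The indices $t$ are the pairs $(m,u)$ with $m\in\omega$ and $u\sub F(A\cap m)$. Put
\[\phi^t_n(y)=\Phi_n(u\cup y)-\Phi_n(u)\quad\mbox{for } y\sub F(A\sm m).\]
This function depends on finitely many coordinates. If it is $200\delta$-additive, Theorem \ref{pr:1} gives a finitely supported $\mu^t_n$ on $F(A\sm m)$ that differs from $\phi^t_n$ by at most $9000\delta$ on every set. Otherwise let $\mu^t_n=0$. In both cases $|\mu^t_n(y)|\le 3$ for all $y$, so $\|\mu^t_n\|\le 6$.

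Fix a sign vector $h$ supported by $F(D_0)$, where $D_0\in\II$ and $D_0\sub A$. Let $\Omega$ be the space of triples $(y_1,y_2,y_3)$ of subsets of $F(A)$ such that $y_1=y_2+y_3$ on $F(D_0)$. It is a product of finite sets $\Omega_s$, $s\in A$. Consider its closed subsets
\[\Omega^j=\{(y_1,y_2,y_3): |\Phi_n(y_1)-\Phi_n(y_2)-\Phi_n(y_3)|\le 50\delta\mbox{ for } n\in B_{h,j}\}.\]

Suppose that they are all nowhere dense. Then for any $j$ and $m$ there is a finite pattern on sites beyond $m$ which no point of $\Omega^j$ follows; to find it, treat the finitely many patterns below $m$ in turn. Apply Lemma \ref{se:2} to the ideal of finite sets and to $\Lambda_s=\Omega_s\cup\{0\}$, where $0$ means `unspecified' and $\Lambda_s=\{0\}$ for $s\notin A$. We obtain $D\in\II$, $D\sub A$, and a triple $(x_1,x_2,x_3)\in V\cap\prod_{s\in D}\Omega_s$ that has no extension in $\bigcup_j\Omega^j$. Extending the triple, we may assume that $D\supseteq D_0$.

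Now $(*)$ gives an extension $y_l$ of each $x_l$, and $(y_1,y_2,y_3)\in\Omega$. The vector $x_1-x_2-x_3$ vanishes on $F(D_0)$, so $|\nu_p(x_1-x_2-x_3)|\le 2\delta$ for $p\in K_h$. Since $45\delta+2\delta<50\delta$, Lemma \ref{em:1}(iii) shows that $(y_1,y_2,y_3)$ lies in some $\Omega^j$, a contradiction.
\medskip

Thus some $\Omega^j$ contains all the points of $\Omega$ that begin with a certain triple $(u_1,u_2,u_3)$ of subsets of $F(A\cap m)$. Let $t=(m,u_1)$ and $n\in B_{h,j}$, and let $y,y'\sub F(A\sm m)$. If $y$ and $y'$ are disjoint, we continue $(u_1,u_2,u_3)$ by
\[(y\cup y',y,y'),\quad (y,y,\emptyset),\quad (y',\emptyset,y'),\quad (\emptyset,\emptyset,\emptyset),\]
and add the four expressions with the signs $+,-,-,+$. This shows that $\phi^t_n$ is $200\delta$-additive. If $y$ and $y'$ agree on $F(D_0)$, the continuations $(y,y,\emptyset)$ and $(y',y,\emptyset)$ give
\begin{equation}\label{em:e}
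|\Phi_n(u_1\cup y)-\Phi_n(u_1\cup y')|\le 100\delta.
\end{equation}

Take a set $x\in X_{A\sm m}$. Apply $(*)$ to $u_1\cup x$ and to $u_1$, with a set $D$ containing $D_0$ and $A\cap m$. Together with \eqref{em:e} this gives
\[|\nu_p(x)-\mu^t_p(x)|\le 2(15\delta+100\delta)+9000\delta=9230\delta\quad\mbox{for } p\in K_h.\]
A sign vector is a difference of two sets, and $\|\nu_p\|_m\le\delta$. Therefore $\|\nu_p-\mu^t_p\|_A\le 18461\delta<1/5$.
\end{proof}

We can now lower the envelope by a fixed factor $\rho=1-\delta/52$.

\begin{proposition}\label{em:4}
In $V[z]$ there are $A'\notin\II$ and a matrix $M$ with rows of norm at most $1$ such that $\|T-M\|_{A'}\le\rho$.
\end{proposition}

\begin{proof}
Let $A$ and $M^t$ be as in Lemma \ref{em:3}, and write $\lambda^t_p=\nu_p-\mu^t_p$. It is enough to find $t$ and $D\in\II$ such that for every $p$
\begin{equation}\label{em:f}
\|\nu_p\|_{A\sm D}\le 1-\delta/4\qquad\mbox{or}\qquad\|\lambda^t_p\|_{A\sm D}\le 1/2.
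\end{equation}
Indeed, put $A'=A\sm D$ and $M=\gamma M^t$, where $\gamma=\delta/26$. The norm $\|\nu_p-\gamma\mu^t_p\|_{A'}$ is at most $1-\delta/4+6\gamma=\rho$ in the first case, and at most $(1-\gamma)+\gamma/2=\rho$ in the second.

Suppose that there are no such $t$ and $D$. We use Lemma \ref{se:2} with $\KK=\II$, letting a function with domain $D$ code a pair $(h,y)$ of sign vectors supported by $F(A\cap D)$. Let $\DD_{t,j}$ consist of those pairs for which there is $p$ with
\[\|\nu_p\|_j<\delta,\quad \nu_p(h)>1-\delta/2,\quad |\lambda^t_p(y)|>1/2,\quad \|\lambda^t_p\|_{A\sm D}<1/4.\]
This set is dense. Given $(h,y)$ with domain $D$, we may assume that $j\sub D$. Take $p$ for which \eqref{em:f} fails; then $\|\nu_p\|_D<\delta/4$. Choose $D'\in\II$, $D'\sub A\sm D$, and sign vectors $h',y'$ supported by $F(D')$, such that
\[\nu_p(h')>1-\delta/4,\quad \lambda^t_p(y')>1/2,\quad \|\lambda^t_p\|_{A\sm(D\cup D')}<1/4.\]
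One of the pairs $(h+h',y\pm y')$, with domain $D\cup D'$, lies in $\DD_{t,j}$.

We obtain sign vectors $h,y\in X_A$ extending a member of every $\DD_{t,j}$. Take $t$ given for this $h$ by Lemma \ref{em:3}, and let $p_j$ be the point associated with the member of $\DD_{t,j}$. By Lemma \ref{em:1}(i) we have $\nu_{p_j}(h)>1-\delta$, so $p_j\in B_{h,j}^*$. Moreover $|\lambda^t_{p_j}(y)|>1/4$. A cluster point $p$ of $(p_j)_j$ lies in $K_h$ and satisfies $|\lambda^t_p(y)|\ge 1/4$, which contradicts the choice of $t$.
\end{proof}

\begin{theorem}\label{em:5}
In $V[z]$, let $T:X\to Z$ be an operator vanishing on finitely supported vectors. Then there are $A\notin\II$ and a matrix $M$ such that $Tx=Mx$ modulo $c_0$ for every $x\in X_A$.
\end{theorem}

\begin{proof}
Assume that $\|T\|\le 1$. Proposition \ref{em:4} gives $A_0$ and $M_0$. It applies to every operator on $X$ of norm at most $1$, so we can use it next for $x\mapsto\rho^{-1}(T-M_0)(x\uhr F(A_0))$, and so on. We get decreasing sets $A_i\notin\II$ and matrices $M_i$, with rows of norm at most $\rho^i$, such that
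\[\|T-M_0-\ldots-M_i\|_{A_i}\le\rho^{i+1}.\]
Let $N=\sum_iM_i$. By Lemma \ref{se:1} some $A\notin\II$ is almost contained in every $A_i$, and then $\eps_m=\|T-N\|_{A\sm m}\to 0$.

Let $N^m$ be obtained from $N$ by restricting the rows to $F(A\sm m)$. Since $T$ vanishes on finitely supported vectors, $\|T-N^m\|_A\le\eps_m$. For the same reason, if $l>m$ then $N^m-N^l$ has norm at most $\eps_m$ in $\ell_\infty(\ell_1)/c_0(\ell_1)$; test it on the finitely many sign vectors supported by $F(A\cap l\sm m)$. This quotient is complete, and any representative $M$ of $\lim_m N^m$ is as required.
\end{proof}

\section{An index for projections}

We continue to assume that $V$ satisfies PFA. Let $\bP$ be the set of partial functions $\omega\to 2$ with coinfinite domains, ordered by extension modulo finite sets. It is $\sigma$-closed, so a generic filter $G$ adds no reals and does not change $Z$. The identity map is a projection of Silver forcing onto $\bP$. Thus a Silver generic function $g$ gives the generic filter $\{a\in\bP: a\sub^* g\}$, and every $G$ is of this form in a further extension.

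In $V[G]$ we put, for $i=0,1$,
\[\UU=\{\omega\sm\dom a: a\in G\},\qquad \II_i=\{a^{-1}(i): a\in G\}.\]
By density, $\UU$ is a Ramsey ultrafilter, in particular a $P$-point. The families $\II_0$ and $\II_1$ are ideals whose intersection consists of the finite sets. Every set outside $\UU$ is a union of a member of $\II_0$ and a member of $\II_1$, and every set in $\UU$ contains infinite members of both. By the Ramsey property, finite sets $F_k$ with $\lim_\UU\min F_k=\infty$ are pairwise disjoint for $k$ in some member of $\UU$ (here $\min\emptyset=\infty$).

Let $Y_i\sub Z$ consist of the classes of vectors supported by members of $\II_i$. Every bounded sequence converges on a member of $\UU$, so
\begin{equation}\label{ip:e}
Z=Y_0\oplus Y_1\oplus\er 1.
\end{equation}
The corresponding projections $P_i$ onto $Y_i$ have norm at most $2$.

\begin{proposition}\label{ip:1}
In $V[G]$, let $T$ be an operator on $Z$ and let $(F_k)_k$ be a block sequence. There are $R\in\UU$, a block sequence $(J_k)_{k\in R}$ and uniformly bounded operators $T^i_k:\ell_\infty(F_k)\to\ell_\infty(J_k)$ such that
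\begin{equation}\label{ip:f}
Tx=\sum_{k\in D}T^i_k(x\uhr F_k)\quad\mbox{modulo } c_0,
\end{equation}
whenever $i\in\{0,1\}$, $D\in\II_i$, $D\sub R$, and $x$ is supported by $F(D)$.
\end{proposition}

\begin{proof}
We give a density argument in Silver forcing, for a $\bP$-name of $T$. By Theorem \ref{em:5}, densely many conditions $a$ force that $T$ agrees with a matrix $\dot M$ on $X_A$, where $A=\omega\sm\dom a$. We may assume that the rows are finitely supported rational vectors on $F(A)$, with a bound on their norms decided by $a$. Write $\mu^g_n$ for the rows given by a generic $g\supseteq a$. Then $\mu^g_n(e_k)\to 0$ for every $k$. A finite change $g'\supseteq a$ of $g$ gives the same $G$ and the same $T$, so $\|\mu^g_n-\mu^{g'}_n\|\to 0$ by Lemma \ref{se:3}.

We extend $a$ step by step, choosing free sites $k_0<k_1<\ldots$ and numbers $n_0<n_1<\ldots$. At stage $l$ let $r=\{k_0,\ldots,k_{l-1}\}$. Two sweeps over $r$ give $n_l$ and a condition such that
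\begin{itemize}
\item[(a)] it forces that for $n\ge n_l$ we have $\|\mu^g_n\uhr F(r)\|\le 2^{-l}$, and $\|\mu^g_n-\mu^{g'}_n\|\le 2^{-l}$ whenever $g'$ differs from $g$ only on $r$;
\item[(b)] each of its extensions to $r$ decides all the rows with $n<n_l$.
\end{itemize}
Then we choose a free site $k_l$ such that $F_{k_l}$ misses the supports of the finitely many rows decided so far. In the end we take a condition that extends all those constructed and has $R=\{k_l: l\in\omega\}$ as its set of free sites.

Let $J_{k_l}=[n_l,n_{l+1})$. A row with $n\in J_{k_l}$ is determined by the values $g(k_0),\ldots,g(k_l)$. Let $\mu^i_n$ be the row given by the values $0,\ldots,0,i$, and let $T^i_{k_l}$ have the rows $\mu^i_n\uhr F_{k_l}$. By the construction, for $n\in J_{k_l}$,
\[\big\|\mu^g_n\uhr F(R)-\mu^{g(k_l)}_n\uhr F_{k_l}\big\|\le 2\cdot 2^{-l}.\]
If $D\in\II_i$ then $g=i$ on almost all of $D$, so \eqref{ip:f} follows.
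\end{proof}

From now on we work in $V[G]$. Let $E$ be the closed sublattice of the ultrapower $(c_0)_\UU$ that consists of those $v=(v_k)_k$ for which $\lim_\UU v_k(j)=0$ for every $j$. It is an AM-space. By truncating the $v_k$ and using the Ramsey property, we can represent every $v\in E$ by vectors with finite, pairwise disjoint supports. For such a representative, let $v[D]\in Z$ be the class of $\sum_{k\in D}v_k$.

Since $\UU$ is a $P$-point, $\|v[D]\|=\|v\|$ for all infinite subsets $D$ of some member of $\UU$. In the same sense, $v[D]$ is linear in $v$ and does not depend on the representative.

\begin{lemma}\label{ip:2}
Let $i\in\{0,1\}$. For every operator $T$ on $Z$ and every $v\in E$ there is a unique $\pi_i(T)v\in E$ such that, for some $R\in\UU$,
\[T(v[D])=(\pi_i(T)v)[D]\quad\mbox{for all } D\in\II_i,\ D\sub R.\]
The map $\pi_i$ is a contractive unital homomorphism from the algebra of operators on $Z$ to the algebra of operators on $E$.
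\end{lemma}

\begin{proof}
Apply Proposition \ref{ip:1} to $F_k=\supp v_k$, and put $\pi_i(T)v=(T^i_kv_k)_k$. Every member of $\UU$ contains an infinite $D\in\II_i$. Hence uniqueness, linearity and the estimate $\|\pi_i(T)v\|\le\|T\|\cdot\|v\|$ follow from the remarks above. Uniqueness implies that $\pi_i$ is unital and multiplicative.
\end{proof}

\begin{proposition}\label{ip:3}
For every operator $T$ on $Z$, the operator $\Delta=\pi_0(T)-\pi_1(T)$ is strictly singular.
\end{proposition}

\begin{proof}
Otherwise Theorem \ref{pr:2}(i) gives $\eps>0$ and disjoint $v^l\in E$ such that $\|v^l\|<1$ and $\|\Delta v^l\|>\eps$ for all $l$. Let $m(k)$ be the largest $m\le k$ such that the supports of $v^l_k$, $l<m$, are disjoint from $m$, and let $F_k$ be the union of these supports for $l<m(k)$. Then $\lim_\UU m(k)=\infty$. After making $F_k$ empty outside a member of $\UU$, we have a block sequence.

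Take $R$, $J_k$ and $T^i_k$ from Proposition \ref{ip:1}, so that $\Delta v^l=((T^0_k-T^1_k)v^l_k)_k$. Any finitely many $v^l$ have representatives that are disjoint for each $k$. Hence, shrinking $R$, we find disjoint nonempty finite sets $S_k$, $k\in R$, with $|S_k|\to\infty$, and disjointly supported vectors $y_s$, $s\in S_k$, in the unit ball of $\ell_\infty(F_k)$, such that
\begin{equation}\label{ip:g}
\|T^0_ky_s-T^1_ky_s\|>\eps\quad\mbox{for } s\in S_k.
\end{equation}
All these sequences belong to $V$. Some $a^0\in G$ forces \eqref{ip:f} for our name of $T$, and we may assume that $R$ is its set of free sites. We shall show that no condition can do this.
\medskip

Return to $V$ and consider the forcing $\bS$ with the set of sites $\bigcup_kS_k$ and with $\vf(A)=\sup_k|A\cap S_k|$. For a generic $z$, let $g$ extend $a^0$ by
\[g(k)=\sum_{s\in S_k}z(s)\bmod 2\quad\mbox{for } k\in R.\]
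Then $g$ is Silver generic. Indeed, any $a\in\bS$ can be extended so that the numbers of free sites in the unfilled sets $S_k$ tend to infinity. The filled sets then define a Silver condition. Any of its extensions can be realized by filling further sets $S_k$ with the right parities, and the remaining free sites still form a large set. From now on $G$, $\UU$, $\II_i$ and $T$ are the objects given by this $g$, while $\II$ is the ideal given by $z$.

Apply Theorem \ref{em:5}, with one-point blocks, to the operator $x\mapsto T(\sum_sx(s)y_s)$. It agrees with a matrix $M$ on $X_A$ for some $A\notin\II$. Put $R_1=\{k: A\cap S_k\neq\emptyset\}$. The complement of $A$ lies in $\II$, so the restriction of $g$ to $\omega\sm R_1$ belongs to $V$.

Choose, in $V$, points $s_k\in A\cap S_k$ for $k\in R_1$. The set $x=\{s_k:k\in R_1\}$ is not large, so $x\in X_A$. Let $M'$ be the matrix whose column at $s_k$ is $T^{g(k)}_ky_{s_k}$ and whose other columns vanish. By \eqref{ip:f}, $M-M'$ sends into $c_0$ every bounded vector from $V$ supported by $\{s_k:k\in D\cap R_1\}$, where $D\notin\UU$. Lemma \ref{se:3} gives $(M-M')x\in c_0$, that is,
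\[T\Big(\sum_{k\in R_1}y_{s_k}\Big)=\sum_{k\in R_1}T^{g(k)}_ky_{s_k}\quad\mbox{modulo } c_0.\]
The left-hand side has a representative $u\in V$, because $G$ adds no reals. By \eqref{ip:g}, for almost all $k\in R_1$ the value $g(k)$ is the only $i$ such that $\|u\uhr J_k-T^i_ky_{s_k}\|<\eps/2$. Thus $g\uhr R_1$ belongs to $V$ too. So $g\in V$, which is impossible.
\end{proof}

\begin{theorem}\label{ip:4}
Let $V$ satisfy PFA and let $G$ be $\bP$-generic over $V$. In $V[G]$ the space $Z=\ell_\infty/c_0$ is isomorphic to $Y_0\oplus Y_1$, and for each $i$ the spaces
\[Z,\ Y_i,\ Y_i^2,\ Y_i^3,\ldots\]
are pairwise nonisomorphic. In particular, $\ell_\infty/c_0$ is not primary.
\end{theorem}

\begin{proof}
The space $Z$ contains a copy of $\ell_\infty$, which is complemented, so $Z$ is isomorphic to its hyperplanes. The first assertion thus follows from \eqref{ip:e}. By symmetry it is enough to prove the second one for $i=0$.

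We apply $\pi_0$ and $\pi_1$ entrywise to operators between finite powers of $Z$. Say that a projection $Q$ on $Z^n$ has {\em index} $d$ if the range of $\pi_1(Q)$ is a subspace of finite codimension $d$ in the range of $\pi_0(Q)$. The identity has index $0$.

We check that $P_0$ has index $1$. Write $E=E'\oplus\er e$, where $e=(e_k)_k$ and $E'=\{v:\lim_\UU v_k(k)=0\}$. Directly from the definition, $\pi_0(P_0)e=e$ and $\pi_1(P_0)e=0$. For $v\in E'$ we may assume that $v_k(k)=0$ for all $k$. Choose $R\in\UU$ on which the sets $\{k\}\cup\supp v_k$ are pairwise disjoint. Then the vectors $v_k$, $k\in R$, are supported by $\omega\sm R$. Split this set into $D_0\in\II_0$ and $D_1\in\II_1$. We get
\[\pi_0(P_0)v=\pi_1(P_0)v=(v_k\uhr D_0)_k\in E'.\]
So $P_0$ has index $1$, and $Y_0^n$ is the range of a projection of index $n$ on $Z^n$.
\medskip

It remains to show that projections $Q,Q'$ of indices $d,d'$ can have isomorphic ranges only if $d=d'$. An isomorphism of the ranges gives operators $U=Q'UQ$ and $W=QWQ'$ such that $WU=Q$ and $UW=Q'$. Let $H_i$ and $H_i'$ be the ranges of $\pi_i(Q)$ and $\pi_i(Q')$. By Lemma \ref{ip:2}, $\pi_i(U)$ maps $H_i$ isomorphically onto $H'_i$.

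Now regard both $\pi_0(U)$ and $\pi_1(U)$ as operators from $H_1$ to $H'_0$. They are isomorphic embeddings whose ranges have codimension $d$ and $d'$, respectively. Their difference is strictly singular by Proposition \ref{ip:3}. Theorem \ref{pr:2}(ii) gives $d=d'$.
\end{proof}

\section{Remarks and questions}

The consistency of PFA requires large cardinals. They can be avoided by the usual reflection argument.

\begin{theorem}\label{rq:1}
If ZFC is consistent, then it does not decide whether $\ell_\infty/c_0$ is primary.
\end{theorem}

\begin{proof}
In view of \cite{DR} and the proof of Theorem \ref{ip:4}, it suffices to find a model in which all instances of Lemma \ref{em:2} hold.

A counterexample to that lemma consists of countable data, namely the partition defining $\vf$, the block sequence and the condition $c^0$, together with a name for $\hT$. We code the name by the set $N\sub H(\omega_1)$ of all $(a,x,n,t)$ such that $a$ forces $\hT x(n)=t$. By Lemma \ref{se:1}(ii), names for $w$ can be replaced by sequences $(\Phi_n)_n$. By Lemma \ref{em:1}(iii), an inequality on $K_h$ is an arithmetical statement about the sequences involved, and forcing such a statement is expressed by quantifying over conditions. Therefore being a counterexample is a first-order property of $(H(\omega_1),\in,N)$. So is the relation `$b$ forces that $d$ and $d'$ conflict'.

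Start with GCH and a diamond sequence on the ordinals $\alpha<\omega_2$ of cofinality $\omega_1$. Perform a countable support iteration of length $\omega_2$ of proper posets of size at most $\aleph_1$. It has the $\aleph_2$-chain condition, and the intermediate models $V_\alpha$ satisfy CH, see \cite{Sh}. If the diamond sequence gives at stage $\alpha$ a name for a counterexample in $V_\alpha$, force with $\bS^+$ below $c^0$ and then with $\bF$, as in the proof of Lemma \ref{em:2}. Under CH the collapse is not needed and both posets have size $\aleph_1$. At the other stages add a Cohen real.

Suppose that the final model contains a counterexample $N$. For all $\alpha$ of cofinality $\omega_1$ in some club, the restricted name gives $N\cap V_\alpha$, and $(H(\omega_1)^{V_\alpha},\in,N\cap V_\alpha)$ is an elementary substructure of $(H(\omega_1),\in,N)$ containing the countable data. One of these restrictions is guessed. It is a counterexample in $V_\alpha$, so an obstruction to it is added. By elementarity, and since $\omega_1$ is preserved, this is an obstruction for $N$ in the final model. But the first part of the proof of Lemma \ref{em:2} shows in ZFC that no obstruction exists.
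\end{proof}

The model of Theorem \ref{ip:4} satisfies Martin's axiom and $2^{\aleph_0}=\aleph_2$. Indeed, given $\aleph_1$ open dense subsets of $\bP$, PFA applied to Silver forcing gives, below any condition, a directed family of $\aleph_1$ conditions meeting them all. Some infinite set is almost contained in all their sets of free sites. Removing it from the domain of their union, we get a common extension in $\bP$. So $\bP$ adds no $\omega_1$-sequences, and both statements pass from $V$ to $V[G]$.

Theorem \ref{ip:4} covers complex scalars too. As a real space, the complexification of $Y_i$ is $Y_i^2$, while that of $Z$ is isomorphic to $Z$.

Each $Y_i$ contains a complemented copy of $Z$, given by any infinite member of $\II_i$. In particular $Y_i$ is isomorphic to $Y_i\oplus\er$, and so to $C(L_i)$, where $L_i=\{\UU\}\cup\bigcup_{D\in\II_i}D^*$. Thus $C(\omega^*)$ and $C(L_i)$ are isomorphic to complemented subspaces of each other without being isomorphic. Specially constructed spaces $C(K)$ with this behaviour exist in ZFC, by a theorem of Koszmider \cite{Ko}.

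Our projections come from the generic filter, and the argument does not tell us what happens in the ground model.

\begin{problem}
Is $\ell_\infty/c_0$ primary under PFA? Is it primary in the Cohen model?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AB} C.D.\ Aliprantis and O.\ Burkinshaw, {\em Positive Operators}, Springer, Dordrecht, 2006.

\bibitem{Ba} J.E.\ Baumgartner, {\em Applications of the proper forcing axiom}, in: Handbook of Set-Theoretic Topology, North-Holland, Amsterdam, 1984.

\bibitem{BK} C.\ Brech and P.\ Koszmider, {\em $\ell_\infty$-sums and the Banach space $\ell_\infty/c_0$}, Fund.\ Math.\ 224 (2014).

\bibitem{Cu} J.\ Cuntz, {\em Generalized homomorphisms between $C^*$-algebras and $KK$-theory}, in: Lecture Notes in Math.\ 1031, Springer, Berlin, 1983.

\bibitem{Do} A.\ Dow, {\em PFA and complemented subspaces of $\ell_\infty/c_0$}, available at \texttt{webpages.charlotte.edu/\~{}adow/primary.pdf}.

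\bibitem{DS} A.\ Dow and S.\ Shelah, {\em More on tie-points and homeomorphism in $\mathbb N^*$}, Fund.\ Math.\ 203 (2009).

\bibitem{DR} L.\ Drewnowski and J.W.\ Roberts, {\em On the primariness of the Banach space $\ell_\infty/c_0$}, Proc.\ Amer.\ Math.\ Soc.\ 112 (1991).

\bibitem{Fa} I.\ Farah, {\em Analytic quotients}, Mem.\ Amer.\ Math.\ Soc.\ 148 (2000), no.\ 702.

\bibitem{FS} I.\ Farah and S.\ Shelah, {\em Trivial automorphisms}, Israel J.\ Math.\ 201 (2014).

\bibitem{KR} N.J.\ Kalton and J.W.\ Roberts, {\em Uniformly exhaustive submeasures and nearly additive set functions}, Trans.\ Amer.\ Math.\ Soc.\ 278 (1983).

\bibitem{Ko} P.\ Koszmider, {\em A $C(K)$ Banach space which does not have the Schroeder--Bernstein property}, Studia Math.\ 212 (2012); arXiv:1106.2917.

\bibitem{KRP} P.\ Koszmider and C.\ Rodr\'{\i}guez-Porras, {\em On automorphisms of the Banach space $\ell_\infty/c_0$}, Fund.\ Math.\ 235 (2016); arXiv:1501.03466.

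\bibitem{LW} I.E.\ Leonard and J.H.M.\ Whitfield, {\em A classical Banach space: $\ell_\infty/c_0$}, Rocky Mountain J.\ Math.\ 13 (1983).

\bibitem{LT} J.\ Lindenstrauss and L.\ Tzafriri, {\em Classical Banach Spaces I}, Springer, Berlin, 1977.

\bibitem{Pl} G.\ Plebanek, {\em On positive embeddings of $C(K)$ spaces}, Studia Math.\ 216 (2013).

\bibitem{Sh} S.\ Shelah, {\em Proper and Improper Forcing}, 2nd ed., Springer, Berlin, 1998.

\bibitem{SS} S.\ Shelah and J.\ Stepr\=ans, {\em PFA implies all automorphisms are trivial}, Proc.\ Amer.\ Math.\ Soc.\ 104 (1988).

\bibitem{Ve} B.\ Veli\v{c}kovi\'c, {\em OCA and automorphisms of $\mathcal P(\omega)/{\rm fin}$}, Topology Appl.\ 49 (1993).

\end{thebibliography}

\end{document}
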